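\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\kk}{\Bbbk}
\newcommand{\FF}{\mathbb F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\co}{co}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\cone}{cone}

\title{The Upper Bound Theorem with arbitrary singularities,\\ and its failure for Witt spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The face numbers of an orientable pseudomanifold exceed those of the cyclic polytope by at most a constant times the sum of the middle Betti numbers of its even-dimensional links. The constant depends only on the dimension. In particular, the Upper Bound Theorem holds whenever these Betti numbers vanish, with no other restriction on the singularities or the number of vertices. Intersection homology cannot replace ordinary homology in this statement: we construct normal four-dimensional Witt spaces with vanishing middle intersection homology, $n$ vertices and $\Theta(n^3)$ facets. The cyclic polytope has $\Theta(n^2)$ facets, so this disproves Kalai's upper bound conjecture for Witt spaces.
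\end{abstract}

\section{Introduction}

A \emph{pseudomanifold} is a finite pure $(d-1)$-dimensional simplicial complex $\Delta$ in which every ridge lies in exactly two facets. No connectivity is assumed. It is \emph{orientable} over a field $\kk$ if it carries a $(d-1)$-cycle that is nonzero on every facet. This is automatic in characteristic $2$. It is \emph{normal} if all links of dimension at least $1$ are connected. Throughout, $\Delta=\lk\varnothing$ counts as a link.

Write $f_i$ for the number of $i$-dimensional faces, $\beta_i$ for the reduced Betti numbers over $\kk$, and $C_d(n)$ for the boundary of the cyclic $d$-polytope with $n$ vertices. A $(d-1)$-dimensional complex with $n$ vertices \emph{satisfies the Upper Bound Theorem} (UBT) if $f_i(\Delta)\le f_i(C_d(n))$ for all $i$.

\subsection*{Previous results}

McMullen \cite{McM} proved the UBT for polytopes and Stanley \cite{St} proved it for homology spheres. Klee \cite{Klee} proved it for Eulerian complexes with sufficiently many vertices. Novik \cite{N98,N05} proved it for odd-dimensional homology manifolds, and for orientable $2k$-dimensional homology manifolds with
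\begin{equation}\label{novik}
\beta_k\le 2\beta_{k-1}+2\sum_{i=0}^{k-3}\beta_i .
\end{equation}
Hersh and Novik \cite{HN} treated classes of odd-dimensional complexes with isolated singularities, including all Eulerian ones. Miller, Novik and Swartz \cite{MNS} studied face rings of singular complexes modulo generic linear forms. Building on that work, Novik and Swartz \cite{NS} proved the UBT for Eulerian pseudomanifolds with homologically isolated singularities and $n\ge 3d-4$. See \cite[\S4.2]{KN} for a survey.

Kalai proposed two extensions to general singular spaces. The first is that the UBT holds when every link of positive even dimension satisfies \eqref{novik}; see \cite[\S7]{N98} and \cite[\S4]{HN}. The second concerns \emph{Witt spaces} \cite{Sie}. These are the orientable pseudomanifolds in which each link of a nonempty face, if it has dimension $2j>0$, has vanishing middle-perversity intersection homology $IH_j$. Kalai conjectured that the UBT holds for Witt spaces whose own middle intersection homology vanishes \cite{K94,K02}. This last condition is vacuous in odd dimensions. We paraphrase only the numerical content of that conjecture.

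\subsection*{New results}

Put $b(F)=\beta_j(\lk F)$ if $F\in\Delta$ and $\dim\lk F=2j\ge2$, and $b(F)=0$ otherwise. Let $B(\Delta)=\sum_F b(F)$.

\begin{main}\label{A}
For each $d\ge3$ there is a constant $c_d$ such that every $\kk$-orientable $(d-1)$-dimensional pseudomanifold $\Delta$ with $n$ vertices satisfies
\[
f_i(\Delta)\le f_i(C_d(n))+c_d\,B(\Delta)\qquad\text{for all }i.
\]
In particular, if every link of positive even dimension has vanishing middle homology, then $\Delta$ satisfies the UBT. For $d=2k+1$ and $1\le s\le d$ we have explicitly
\begin{equation}\label{explicit}
f_{s-1}(\Delta)\le f_{s-1}(C_d(n))+2\binom dk\binom{k}{d-s}\sum_F\frac{|F|!}{2^{|F|/2}}\,b(F).
\end{equation}
\end{main}

For orientable pseudomanifolds, this proves the case of Kalai's first conjecture in which the middle Betti numbers vanish. That case includes every even-dimensional one with isolated singularities and no middle homology. It also allows singular sets of any dimension, as in any triangulation of the join $S^a*(S^1\times S^m)$ with $m\ge a+3$.

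The error term has the right order. Trivially $B(\Delta)\le 3^df_{d-1}(\Delta)$. So whenever $\Delta$ has at least twice as many facets as $C_d(n)$, the numbers $f_{d-1}(\Delta)$ and $B(\Delta)$ agree up to factors depending only on $d$.

\begin{main}\label{B}
There is a constant $c>0$ such that, for all large $n$, some normal oriented $4$-dimensional pseudomanifold $X$ with $n$ vertices has the following properties.
\begin{enumerate}
\item Every edge link is a $2$-sphere. Thus $X$ is a Witt space with isolated singularities.
\item $IH_2(X;\kk)=0$ for every field $\kk$.
\item $f_4(X)\ge cn^3$.
\end{enumerate}
For every $d\ge5$ there are normal $(d-1)$-dimensional Witt spaces with vanishing middle intersection homology, $n$ vertices and $\Omega(n^{\lfloor 3d/5\rfloor})$ facets.
\end{main}

Since $f_{d-1}(C_d(n))=\Theta(n^{\lfloor d/2\rfloor})$, Kalai's second conjecture fails in dimensions $4$ and $6$ and in all dimensions at least $8$. Dimension $4$ is the first possible one, because normal Witt spaces of lower dimension are manifolds. The exponent $3$ is optimal, because spherical edge links give $10f_4=6f_2-4f_1$.

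We do not settle dimensions $5$ and $7$, the full first conjecture, or Klee's conjecture that all Eulerian complexes satisfy the UBT.

\section{The defect of duality}

In Sections 2--4, $\Delta$ is as in Theorem~\ref{A}, with vertex set $[n]$. Until the last paragraph of Section~4 we assume $d=2k+1$. We may assume $\kk$ is infinite. Let $S=\kk[x_1,\dots,x_n]$ and let $R=\kk[\Delta]$ be the face ring. Complexes of modules are bounded and indexed cohomologically, so $M[-q]$ is the module $M$ placed in degree $q$.

The fundamental cycle maps $R$ to its dualizing complex. For a sphere this map is a quasi-isomorphism. In general we will decompose its cone into two parts, and show that only the place where the parts meet can contribute excess faces.

\subsection*{Squarefree modules}

A \emph{squarefree} $S$-module $M$ \cite{Y} is equivalent to the collection of its multigraded components $M_F$, $F\subseteq[n]$, together with commuting maps $M_F\to M_G$ for $F\subseteq G$. Put
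\[
E_F=S/(x_i:i\notin F),\qquad L_F=\Big(\prod_{i\in F}x_i\Big)E_F .
\]
A map $M\to E_F$ is the same as a linear functional on $M_F$. If $M_G=0$ for all $G\supsetneq F$, then $M_F$ generates a submodule $L_F\otimes M_F$. Hence every $M$ has a filtration in which $L_F$ occurs $\dim M_F$ times.

Let $Z$ be a complex of squarefree modules. Its \emph{stalk} at $F$ is the complex $Z_F$. Its \emph{costalk} $\co_FZ$ is the total complex of
\[
Z_F\to\bigoplus_{G\supset F,\ |G\setminus F|=1}Z_G\to\bigoplus_{G\supset F,\ |G\setminus F|=2}Z_G\to\cdots ,
\]
with simplicial coboundary signs and with $Z_F$ in column $0$. Both operations are exact and preserve quasi-isomorphisms. Directly from the definitions,
\begin{equation}\label{table}
\begin{aligned}
(E_G)_F&=\kk\ \text{ if }F\subseteq G,&\qquad \co_FE_G&\simeq\kk\ \text{ if }F=G,\\
(L_G)_F&=\kk\ \text{ if }F=G,& \co_FL_G&=\kk[-|G\setminus F|]\ \text{ if }F\subseteq G,
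\end{aligned}
\end{equation}
and these complexes are acyclic in all other cases.

\subsection*{Generic linear forms}

Choose linear forms $\theta_1,\dots,\theta_d$ whose coefficient matrix has no vanishing minor, and let $P=\kk[\theta_1,\dots,\theta_d]$. For a complex $Z$ of finitely generated graded $P$-modules, put
\[
T^{i,j}(Z)=H^i(Z\otimes^{\mathbf L}_P\kk)_j .
\]
Its dimension is the number of summands $P(-j)$ in term $i$ of the minimal free complex quasi-isomorphic to $Z$.

For $|F|\le d$, the module $E_F$ is the quotient of $P$ by $d-|F|$ independent linear forms, and $L_F\cong E_F(-|F|)$. The Koszul resolution gives
\begin{equation}\label{strand}
T^{i,j}(E_F[-q])=0\ \text{ unless }i+j=q,\qquad
T^{i,j}(L_F[-q])=0\ \text{ unless }i+j=q+|F|.
\end{equation}
It also gives $\dim T^{-1,k+1}(E_\varnothing[-k])=\binom d{k+1}=\binom dk$.

Fix $1\le s\le d$. A bar denotes reduction modulo $\theta_1,\dots,\theta_{s-1}$. Put
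\[
\Psi^i(Z)=H^i(Z\otimes_P^{\mathbf L}\bar P)_s .
\]
The following is a case of \cite[Lemma 8.2 and Proposition 8.3]{MNS}.

\begin{lemma}\label{psi}
For $|F|\le d$ and $i\ne0$ we have $\Psi^i(L_F)=0$. Moreover $\dim\bar R_s=f_{s-1}(\Delta)$.
\end{lemma}

\begin{proof}
If $|F|\le s-1$, the Koszul homology of $L_F$ is an exterior algebra on $s-1-|F|$ generators, shifted up by $|F|$. It vanishes in degree $s$. If $|F|\ge s$, the forms are regular on $L_F$, and $(\bar L_F)_s$ has dimension $1$ for $|F|=s$ and $0$ otherwise. Now filter $R$ by the modules $L_F$ with $F\in\Delta$.
\end{proof}

\subsection*{The complex $K$}

Let $D^q=\bigoplus_{G\in\Delta,\,|G|=d-q}E_G$. The differential of $D$ consists of the natural projections with simplicial boundary signs. This is the standard dualizing complex of $R$ (compare \cite[\S5.7]{BH}). In the graded derived category of $P$,
\begin{equation}\label{dual}
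D\simeq \mathbf R\!\Hom_P(R,P(-d)).
\end{equation}
Indeed, by local duality the right side is the graded vector space dual of the \v Cech complex of $R$, shifted by $[-d]$. By Hochster's formula, the cohomology of this dual lies in multidegrees belonging to $\mathbb N^n$. Its subcomplex in those multidegrees is $D$.

An orientation $\sum_G\mu_GG$ defines a chain map $\phi:R\to D$ by $1\mapsto(\mu_G)_G$. Let
\[
K=\cone\phi=(R\to D^0\to\cdots\to D^d),
\]
with $R$ in degree $-1$.

\begin{lemma}\label{middle}
If $|F|\le 2k$ is even and $q=k-|F|/2$, then $H^q(K_F)$ and $H^q(\co_FK)$ both have dimension at most $b(F)$.
\end{lemma}

\begin{proof}
Both vanish if $F\notin\Delta$. Otherwise $\dim\lk F=2q$.

The stalk of $K$ at a facet is $\kk\to\kk$, and at a ridge it is $\kk\to\kk^2\to\kk$. Both are exact, which settles the case $q=0$.

Let $q\ge1$. The complex $D_F$ is the augmented chain complex of $\lk F$, with its top term in degree $0$. So $H^q(K_F)=\tilde H_q(\lk F)$. By \eqref{table}, $\co_FD$ has cohomology only in degree $d-|F|=2q+1$. Therefore $H^q(\co_FK)$ embeds in $H^{q+1}(\co_FR)=\tilde H^q(\lk F)$.
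\end{proof}

\section{Decomposing $K$}

\begin{proposition}\label{peel}
There is a distinguished triangle $\cL\to K\to\cE\to\cL[1]$ with the following properties.
\begin{enumerate}
\item $\cL$ is an iterated extension of complexes $L_F[-q]$ with $|F|\le d$ and $q>k-|F|/2$.
\item $\cE$ is an iterated extension of complexes $E_F[-q]$ with $|F|\le d$ and $q\le k-|F|/2$.
\item The number $m$ of factors $E_\varnothing[-k]$ in $\cE$ satisfies $m\le 2\sum_F |F|!\,2^{-|F|/2}\,b(F)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Construction.} Starting with $Z^{(d)}=K$, we construct complexes $Z^{(t)}$ whose stalks are zero at all sets of size greater than $t$.

Given $Z^{(t)}$, put $V_G=H^*(Z^{(t)}_G)$ for $|G|=t$, regarded as a complex with zero differential. Write $Z^{(t)}_G$ as the direct sum of $V_G$ and an acyclic complex. Split $V_G=V_G^+\oplus V_G^-$, where $V_G^+$ is the part in degrees greater than $k-t/2$ and $V_G^-$ is the rest. Put
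\[
\cL_t=\bigoplus_{|G|=t}L_G\otimes V_G^+,\qquad \cE_t=\bigoplus_{|G|=t}E_G\otimes V_G^- .
\]
The inclusions of the $V_G^+$ make $\cL_t$ a subcomplex of $Z^{(t)}$. The projections to the $V_G^-$ define a chain map $Z^{(t)}/\cL_t\to\cE_t$, which is a quasi-isomorphism on stalks at sets of size $t$.

In $\cone(Z^{(t)}/\cL_t\to\cE_t)[-1]$, those stalks therefore generate an acyclic subcomplex. Let $Z^{(t-1)}$ be the quotient by this subcomplex. We have distinguished triangles
\begin{equation}\label{triangles}
\cL_t\to Z^{(t)}\to Z^{(t)}/\cL_t\to\cL_t[1],\qquad
Z^{(t-1)}\to Z^{(t)}/\cL_t\to\cE_t\to Z^{(t-1)}[1].
\end{equation}
Since $Z^{(-1)}=0$, the complex $K$ is an iterated extension of $\cL_d,\dots,\cL_0,\cE_0,\dots,\cE_d$, listed from subobject to quotient. Extensions are associative by the octahedral axiom. Grouping the factors gives a triangle satisfying (1) and (2).

\emph{Counting.} For a set $F$ of even size $e\le2k$, put $q=k-e/2$ and $m_F=\dim V_F^q$. Thus $m=m_\varnothing$. We claim that
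\begin{equation}\label{rec}
m_F\le 2b(F)+\sum_{G\supset F,\ |G|=e+2}m_G,
\end{equation}
where the sum is omitted if $e=2k$.

First consider a stage $t\ge e+2$. By \eqref{table}, both $(\cL_t)_F$ and $\co_F\cE_t$ are acyclic. So \eqref{triangles} gives exact sequences
\begin{gather*}
\bigoplus_G (V_G^-)^{q-1}\to H^q(Z^{(t-1)}_F)\to H^q(Z^{(t)}_F),\\
H^q(\co_FZ^{(t)})\to H^q(\co_FZ^{(t-1)})\to\bigoplus_G(V_G^+)^{q+1-(t-e)},
\end{gather*}
where $G$ ranges over the $t$-element sets containing $F$.

The first direct sum can be nonzero only if $q-1\le k-t/2$, that is, only if $t=e+2$. It then has dimension $\sum_Gm_G$. The second can be nonzero only if $q+1-(t-e)>k-t/2$. This means $t<e+2$, so the second sum always vanishes. By Lemma~\ref{middle}, the complex $Z=Z^{(e+1)}$ therefore satisfies
\begin{equation}\label{before}
\dim H^q(Z_F)\le b(F)+\sum_{G\supset F,\ |G|=e+2}m_G,\qquad \dim H^q(\co_FZ)\le b(F).
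\end{equation}

Now consider the stage $t=e+1$. Here $k-t/2=q-\frac12$, so $(V_G^-)^{q-1}$ is all of $H^{q-1}(Z_G)$. We obtain an exact sequence
\[
H^{q-1}(Z_F)\xrightarrow{\ \rho\ }\bigoplus_{G\supset F,\ |G|=e+1}H^{q-1}(Z_G)\to V_F^q\to H^q(Z_F).
\]
The stalks of $Z$ vanish at larger sets, so $\co_FZ$ has only the two columns $Z_F\to\bigoplus_GZ_G$. Its long exact sequence embeds the cokernel of $\rho$ in $H^q(\co_FZ)$. Together with \eqref{before}, this proves \eqref{rec}.

Iterating \eqref{rec} proves (3), because there are $|F|!/2^{|F|/2}$ chains from $\varnothing$ to $F$ that add two elements at each step.
\end{proof}

\section{Proof of Theorem~\ref{A}}

Every factor $L_F[-q]$ of $\cL$ has $q\ge0$ and $q+|F|\ge k+1$. Every factor $E_F[-q]$ of $\cE$ has $q\le k$, with equality only for the $m$ factors $E_\varnothing[-k]$. Lemma~\ref{psi}, \eqref{strand} and long exact sequences give
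\begin{gather}
\Psi^{-1}(\cL)=0,\qquad T^{0,j}(\cL)=0\quad(j\le k),\label{Lvan}\\
T^{-1,j}(\cE)=0\quad(j\ge k+2),\qquad \dim T^{-1,k+1}(\cE)\le m\binom dk.\label{Evan}
\end{gather}

Let $\cdots\to J^{-1}\to J^0$ be the minimal free resolution of $R$ over $P$. Write $J^0=N\oplus N'$, where $N$ is generated in degrees at most $k$ and $N'$ in degrees at least $k+1$. Put $M^\vee=\Hom_P(M,P(-d))$. Since $d=2k+1$, the module $N^\vee$ is generated in degrees at least $k+1$, and $N'^\vee$ in degrees at most $k$.

By \eqref{dual}, $\phi$ is represented by a chain map $J\to J^\vee$. Over $P$ we therefore have
\[
K\simeq\big(\cdots\to J^{-1}\to N\oplus N'\xrightarrow{\ \phi\ }N'^\vee\oplus N^\vee\to(J^{-1})^\vee\to\cdots\big),
\]
with $N\oplus N'$ in degree $-1$. For degree reasons $\phi(N)\subseteq N'^\vee$. So this complex has a subcomplex $U$ with quotient $Y$, where
\[
U=(N\to N'^\vee\to(J^{-1})^\vee\to\cdots),\qquad Y=(\cdots\to J^{-1}\to N'\to N^\vee).
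\]

The quotient of $\bar R$ by the image of $\bar N$ is the cokernel of $\bar J^{-1}\to\bar N'$. This cokernel maps to $\overline{N^\vee}$ with kernel $H^{-1}(\bar Y)$. By Lemma~\ref{psi},
\begin{equation}\label{three}
f_{s-1}(\Delta)=\dim\bar R_s\le\dim\bar N_s+\dim(\overline{N^\vee})_s+\dim\Psi^{-1}(Y).
\end{equation}

For $j\le k$, the number of generators of $N$ of degree $j$ is
\[
\dim\big(R/(\theta_1,\dots,\theta_d)\big)_j\le\binom{n-d+j-1}{j}=h_j(C_d(n))=h_{d-j}(C_d(n)).
\]
Also $\dim\bar P(-j)_s=\binom{d-j}{d-s}$ for $0\le j\le d$. Hence the first two terms on the right of \eqref{three} add up to at most
\[
\sum_{j=0}^d\binom{d-j}{d-s}h_j(C_d(n))=f_{s-1}(C_d(n)).
\]

To bound the third term, let $Z$ be the cone of the composite $\cL\to K\to Y$. The octahedral axiom gives distinguished triangles
\[
\cL\to Y\to Z\to\cL[1],\qquad \cE\to Z\to U[1]\to\cE[1].
\]
For $j\le k$ we have $T^{-1,j}(Y)=0$, because $Y^{-1}=N'$. The first triangle and \eqref{Lvan} give $T^{-1,j}(Z)=0$. For $j\ge k+1$ we have $T^{0,j}(U)=0$, because $U^0=N'^\vee$. The second triangle then shows that $T^{-1,j}(Z)$ is a quotient of $T^{-1,j}(\cE)$.

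By \eqref{Evan}, term $-1$ of the minimal free model of $Z$ is thus a sum of at most $m\binom dk$ copies of $P(-k-1)$. Since $\Psi^{-1}(\cL)=0$, we conclude that
\[
\dim\Psi^{-1}(Y)\le\dim\Psi^{-1}(Z)\le m\binom dk\binom k{d-s}.
\]
With Proposition~\ref{peel}(3), this proves \eqref{explicit}, and hence the theorem for odd $d$.

For even $d\ge4$ we sum over vertex links, as in \cite{HN}. Each is an orientable pseudomanifold with at most $n-1$ vertices. Each vertex link of $C_d(n)$ has the face numbers of $C_{d-1}(n-1)$. So for $i\ge1$,
\begin{align*}
(i+1)f_i(\Delta)=\sum_vf_{i-1}(\lk v)&\le nf_{i-1}(C_{d-1}(n-1))+c_{d-1}\sum_vB(\lk v)\\
&\le(i+1)f_i(C_d(n))+d\,c_{d-1}B(\Delta).
\end{align*}
This completes the proof.\qed

\section{Proof of Theorem~\ref{B}}

\subsection{The topological condition, and tubes}

Let $X$ be a $4$-dimensional cell complex with an integral fundamental cycle $[X]$. Say that $X$ has \emph{trivial form} if $\langle a\smile b,[X]\rangle=0$ for all fields $\kk$ and all $a,b\in H^2(X;\kk)$. By naturality, this property passes from $X$ to $X'$ if some map $X\to X'$ sends $[X]$ to $[X']$.

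Suppose $X$ is an oriented pseudomanifold that is a manifold away from its vertex set $V$. Then $IH_2(X)$ is the image of $H_2(X\setminus V)\to H_2(X)$ \cite{GM}. Lefschetz duality identifies $H_2(X\setminus V)$ with $H^2(X,V)=H^2(X)$, and identifies this map with cap product by $[X]$. So \emph{trivial form implies $IH_2(X;\kk)=0$ for every field}.

Call an oriented simplicial $4$-pseudomanifold \emph{admissible} if it has trivial form and each edge link is a disjoint union of $2$-spheres. We need a normal admissible complex with many facets.

Let $X$ be admissible. Let $\sigma=F\cup\{x_1,\dots,x_r\}$ and $\tau=F\cup\{y_1,\dots,y_r\}$ be facets with $\sigma\cap\tau=F$ and $|F|\le2$, such that no $x_iy_j$ is an edge. If $|F|=2$, assume also that they determine different components of $\lk F$. Let $\Sigma$ be the boundary of the stacked $5$-ball with facets
\[
F\cup\{x_1,\dots,x_i,y_i,\dots,y_r\},\qquad 1\le i\le r.
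\]
Then $X\cap\Sigma$ consists of the faces of $\sigma$ and $\tau$. After swapping $y_1$ and $y_2$ if necessary, we can orient $\Sigma$ so that both facets cancel in $[X]+[\Sigma]$. We say that $X'=(X\cup\Sigma)\setminus\{\sigma,\tau\}$ is obtained by adding a \emph{tube at $F$}.

\begin{lemma}\label{tube}
The complex $X'$ is admissible. It has the same vertices as $X$ and more facets. Its new edges are among the $x_iy_j$, and their links are spheres. The components of $\lk F$ containing $\sigma\setminus F$ and $\tau\setminus F$ become joined. Links of old edges other than $F$ change at most by a connected sum with a sphere, and no vertex link gains a component.
\end{lemma}

\begin{proof}
A new edge has the same link as in $\Sigma$. If $e\ne F$ is an edge of $\sigma$ or $\tau$, its new link is the connected sum of $\lk_Xe$ and $\lk_\Sigma e$ along a triangle. If $F$ is an edge, two different spheres in its link are joined by an annulus. The graph of a vertex link changes only by the addition of a connected graph that meets it.

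Finally, $X'$ contains the $3$-skeleton of $X\cup\Sigma$, so classes in $H^2(X')$ extend to $X\cup\Sigma$. Their products vanish on $[X]$ and on the sphere $[\Sigma]$, hence on $[X']=[X]+[\Sigma]$.
\end{proof}

\subsection{A colored cube}

Let $p\equiv1\pmod7$ be prime. All implied constants below are independent of $p$. Since $-7$ is a square modulo $p$, we can choose $\alpha\in\FF_p$ with $\alpha^2-\alpha+2=0$. Substitution shows that $\alpha\notin\{0,\pm1,\pm2\}$.

Let $Q$ be the graph of the cube, with nodes $o,o',u_j,w_j$ for $j\in\mathbb Z/3$. Its twelve edges receive six colors:
\[
ou_j\text{ and }u_{j+1}w_j\text{ have color }j,\qquad o'w_j\text{ and }w_{j+1}u_j\text{ have color }j'.
\]
Each node sees three distinct colors, and different nodes see different triples. Let $e_0,e_1,e_2$ be a basis of $\FF_p^3$. Assign directions to the colors and positions to the nodes by
\begin{gather*}
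g_j=e_j,\qquad g_{j'}=e_j-\alpha e_{j+1}-e_{j+2},\\
\pi(o)=0,\quad\pi(u_j)=e_j,\quad\pi(w_j)=\alpha e_j+e_{j+1},\quad\pi(o')=\tfrac\alpha2(e_0+e_1+e_2).
\end{gather*}
Every edge is then parallel to the direction of its color:
\begin{equation}\label{lengths}
\begin{aligned}
\pi(u_j)-\pi(o)&=g_j,&\qquad\pi(w_j)-\pi(u_{j+1})&=\alpha g_j,\\
\pi(u_j)-\pi(w_{j+1})&=g_{j'},&\pi(w_j)-\pi(o')&=\tfrac\alpha2g_{j'}.
\end{aligned}
\end{equation}
Going once around a cycle of $Q$ and adding these identities with signs gives a relation $\sum_ct_cg_c=0$. Call $t\in\FF_p^6$ the \emph{monodromy} of the cycle.

For a set $I$ of colors, a subscript $I$ on a colored graph means that we \emph{delete} the edges with colors in $I$ and keep all nodes.

\begin{lemma}\label{cube}
\begin{enumerate}
\item Any three of the six vectors $g_c$ are linearly independent.
\item The monodromy of a cycle has $t_c\ne0$ exactly for the colors $c$ on the cycle.
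\item If $|I|\ge3$, then $Q_I$ is a forest. If $|I|=2$, then every component of $Q_I$ contains a cycle.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We need all minors of the circulant matrix with first row $(1,-\alpha,-1)$ to be nonzero. Its entries are nonzero, its $2\times2$ minors are $\pm(1\pm\alpha)$, and its determinant is $-\alpha(1+\alpha)$.

(2) By \eqref{lengths}, a color on the cycle contributes $\pm1$, $\pm\lambda$ or $\pm1\pm\lambda$, where $\lambda\in\{\alpha,\alpha/2\}$. None of these is zero.

(3) By (1) and (2), every cycle has at least four colors. This proves the first statement. Now let $|I|=2$, so that four edges are deleted, and suppose some component is a tree with $r$ nodes. No node is isolated and eight edges remain, so $2\le r\le6$. Any such set of nodes of the cube has at least four outgoing edges. Hence all four deleted edges leave it. Counting degrees gives $3r=2(r-1)+4$, so $r=2$. These two nodes then see the same triple of colors, a contradiction.
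\end{proof}

\subsection{A large cover}

Define a colored graph $\Gamma$ whose nodes are the triples $(u,y,x)$ such that
\[
u\text{ is a node of }Q,\qquad y\in C_1(Q;\FF_2),\ \ \partial y=u+o,\qquad x\in\FF_p^6,\ \ \sum_cx_cg_c=\pi(u).
\]
For an edge $\epsilon=uu'$ of color $c$ with $\pi(u')-\pi(u)=\lambda g_c$, join $(u,y,x)$ to $(u',y+\epsilon,x')$, where $x'$ is obtained by adding $\lambda$ to $x_c$. Then $\Gamma$ is a covering graph of $Q$ with $8\cdot32\cdot p^3$ nodes. In particular it is bipartite.

The \emph{label of color $c$} of a node consists of $c$, the coordinate $x_c$, and the coefficients of $y$ on the two edges of color $c$. It is constant along edges of the other colors. There are at most $24p$ labels, and each belongs to $O(p^2)$ nodes.

\begin{lemma}\label{labels}
Let $|I|\ge3$. The components of $\Gamma_I$ are trees with at most eight nodes. Two nodes lie in the same component if and only if they have the same labels of all colors in $I$.
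\end{lemma}

\begin{proof}
The graph $\Gamma_I$ covers the forest $Q_I$, which gives the first statement. Suppose $(u,y,x)$ and $(u',y',x')$ have the same labels on $I$. Then $y+y'$ is a chain in $Q_I$ with boundary $u+u'$, so it is a path from $u$ to $u'$. Its lift from $(u,y,x)$ ends at a node $(u',y',x'')$. The vectors $x'$ and $x''$ agree on $I$, and $\sum_c(x'_c-x''_c)g_c=0$. So $x'=x''$ by Lemma~\ref{cube}(1). The converse is clear.
\end{proof}

Now let $|I|=2$. By Lemma~\ref{cube}, every component of $\Gamma_I$ contains a cycle that winds at least $p$ times around a cycle of $Q_I$. The starting nodes of the first $p$ turns have pairwise distinct labels in each color outside $I$. Since $\Gamma_I$ has as many edges as nodes, each component has exactly one cycle. Over all pairs $I$ there are $O(p^2)$ such cycles.

We mark one node on each of these cycles so that \emph{every label belongs to $O(p)$ marked nodes}. A given label occurs as one of the two constant labels on only $O(p)$ cycles, so it suffices to control the other four labels. Choose the marks greedily, avoiding labels already used $Mp$ times. For a large constant $M$, fewer than $p$ labels are ever forbidden. Each excludes at most one of the $p$ starting nodes, so a choice is always available.

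From each cycle delete an edge at its marked node, and call the resulting graph $\Gamma'$. Then $\Gamma'_I$ is a forest whenever $|I|\ge2$.

Call a node \emph{near} if it is within distance $8$ of a marked node in $\Gamma$. Along a path of bounded length, a label can change in only boundedly many ways. So there are $O(p^2)$ near nodes, and every label belongs to $O(p)$ of them.

\subsection{An admissible complex}

We use the standard construction of a cell complex from a colored graph. Take one $5$-simplex for each node, with vertices indexed by the six colors. For each edge of $\Gamma'$ of color $c$, glue the two simplices along the faces opposite $c$, preserving colors. In the resulting complex $W$, the cells with color set $I$ correspond to the components of $\Gamma'_I$.

Let $X_0$ be the union of the unglued $4$-faces. There are at least three for each node, hence at least $768p^3$.

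The link of an edge of $W$ consists of tetrahedra glued in the pattern of a tree. It is a stacked $3$-ball, and its boundary contains all its vertices and edges. Hence every edge link of $X_0$ is a $2$-sphere, and $X_0$ contains the $3$-skeleton of $W$.

Orient the simplices according to the bipartition of $\Gamma$. The boundary of their sum is a fundamental cycle of $X_0$. This cycle bounds in $W$, and classes in $H^2(X_0)$ extend to $W$. So $X_0$ has trivial form.

Identify vertices with equal labels, and edges with equal pairs of labels. The result $X_1$ is a regular cell complex whose closed cells are simplices. It has trivial form, and its edge links are disjoint unions of spheres.

It remains to deal with higher cells that have the same vertex set. A triangle with color set $I$ determines a tree of $\Gamma_I$. Call a cell \emph{bad} if it contains a triangle whose tree contains a deleted edge. A cell containing a bad cell is bad. By Lemma~\ref{labels}, cells that are not bad are determined by their vertices, and bad cells lie only in the simplices of near nodes.

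In order of increasing dimension, replace each bad cell by the cone over its already subdivided boundary. Every resulting cell is determined by its vertices, so we obtain a simplicial complex $X_2$. The interior of each new edge lies where $X_1$ is a PL manifold, so its link is a sphere. Thus $X_2$ is admissible.

Call the old vertices \emph{large} and the new vertices \emph{small}. A cell of dimension at least $2$ lies in at most eight simplices of $W$. With the bounds on near nodes, this gives
\begin{equation}\label{degrees}
\text{there are $O(p)$ large vertices of degree $O(p)$, and $O(p^2)$ small vertices of degree $O(1)$.}
\end{equation}

For $|I|=2$, each component of $\Gamma'_I$ is incident to a deleted edge of $\Gamma_I$. The $4$-face left unglued by that deletion is bad. So every component of the link of an old edge contains a small vertex. The same follows for every component of the link of a large vertex. All other vertex and edge links are connected.

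\subsection{Connecting the links}

Subdivide the interior of each facet $\sigma$ of $X_2$ that contains a small vertex, as follows. For each vertex or edge $F\subset\sigma$, create two facets $F\cup A$, called \emph{ports at $F$}, such that the thirty sets $A$ are pairwise disjoint and consist of vertices interior to $\sigma$. To create one port, take a facet inside $\sigma$ that contains $F$ and is not already a port, and replace its other vertices one at a time by stellar subdivisions of facets. This takes boundedly many subdivisions for each $\sigma$. Declare the new vertices small.

For each vertex or edge $F$ with disconnected link, order the components of the link. Each contains two ports at $F$. Join consecutive components by tubes at $F$, using each port at most once. The required non-adjacency holds because the two ports lie in different facets of $X_2$ and the sets $A$ are disjoint.

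By Lemma~\ref{tube}, we obtain an admissible complex $X_3$ with connected vertex and edge links. Each large vertex of $X_2$ lies in $O(p)$ of the subdivided facets, so \eqref{degrees} still holds.

\subsection{Removing the small vertices}

Take a $2$-sphere with $p$ vertices and maximum degree $6$, for example the boundary of the stacked ball with facets $\{i,i+1,i+2,i+3\}$. Its join with a $p$-cycle is a $4$-sphere with $2p$ vertices and $p(2p-4)$ facets. Each vertex lies in at most $6p$ facets. Add $\ell$ disjoint copies of this sphere to $X_3$, for a constant $\ell$ chosen below. Call them the \emph{reservoir}.

Process the small vertices one at a time. For the current vertex $v$, choose any facet $\sigma\ni v$. Choose an original reservoir facet $\tau$, not chosen before, such that each vertex of $\tau$
\begin{itemize}
\item has graph distance at least $3$ from $v$ in the current complex, and
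\item lies in fewer than $p$ previously chosen facets $\tau$.
\end{itemize}
Identify $v$ with a vertex $w\in\tau$. By the distance condition, no other faces are identified, edge links are unchanged, and the link of $w$ acquires a second component. Now add a tube at $\{w\}$ between $\sigma$ and $\tau$, which the distance condition also permits. The result is again admissible, with connected vertex and edge links, and has one fewer small vertex.

We check that $\tau$ always exists. The constants in the next two paragraphs do not depend on $\ell$.

A vertex outside the reservoir never acquires new neighbors outside the reservoir. Its degree rises only when one of its small neighbors is processed, and then by at most $4$. So its degree never exceeds five times its initial degree.

A reservoir vertex gains $O(1)$ neighbors each time it lies in $\tau$, and this happens at most $p$ times. These are the only occasions on which it gains small neighbors. Otherwise its degree rises only when a small neighbor is processed, again by at most $4$. Thus all degrees remain $O(p)$, and small vertices keep degree $O(1)$. It follows that $O(p)$ vertices are within distance $2$ of $v$. There are $O(p^2)$ steps, so only $O(p)$ vertices ever lie in $p$ chosen facets. In total, $O(p^2)$ reservoir facets are excluded.

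There are $\ell p(2p-4)$ reservoir facets, so a sufficiently large constant $\ell$ works. At the end, join the connected components by tubes at $\varnothing$. We obtain a normal admissible complex with at most $(24+2\ell)p$ vertices and at least $768p^3$ facets.

For all large $x$ there is a prime $p\equiv1\pmod7$ in $[x/2,x]$. Taking $x=n/(24+2\ell)$ and subdividing facets to reach exactly $n$ vertices proves the four-dimensional statement.

\subsection{Higher dimensions}

An oriented pseudomanifold of positive dimension is a Witt space with vanishing middle intersection homology exactly when its open cone is Witt. The open cone on a join is the product of the open cones. Products of Witt spaces are Witt, and the Witt condition is independent of the stratification \cite{Sie}, \cite[\S9.1]{Fr}.

Write $d=5a+r$ with $0\le r\le4$. Join $a$ copies of the four-dimensional example with the boundary of a cyclic $r$-polytope, each on $\Theta(n)$ vertices. For $r=1$ use $S^0$ as the last factor, and for $r=0$ omit it. The join is normal and its open cone is Witt. It has
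\[
\Omega(n^{3a+\lfloor r/2\rfloor})=\Omega(n^{\lfloor3d/5\rfloor})
\]
facets. This completes the proof of Theorem~\ref{B}.\qed

\section{A remark on Hilbert functions}

The proofs in \cite{N98,NS} start from a formula for the Hilbert function of $R/(\theta_1,\dots,\theta_d)$ in terms of face numbers and topology. Miller, Novik and Swartz \cite[Question 4.2]{MNS} asked whether, for generic $\theta_i$, these data always determine the Hilbert function. For isolated singularities the face numbers and the PL type suffice \cite{NS}. In general the answer is no, so that route to Theorem~\ref{A} is unavailable.

Let $O_m$ denote the $m$-cycle, and let $\Delta=O_m*(O_a\sqcup O_b)$ with $m\ge4$. Here $d=4$, and there is an exact sequence
\[
0\to R\to\kk[O_m*O_a]\oplus\kk[O_m*O_b]\to\kk[O_m]\to0 .
\]
The middle term is free over $P$, and the last has projective dimension $2$. So $\Tor^P_i(R,\kk)=0$ for $i\ge2$, and $\Tor_1^P(R,\kk)=\Tor_2^P(\kk[O_m],\kk)$.

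The ring $\kk[O_m]$ is its own graded canonical module. Hence the degree $3$ part of the last space is dual to $(\kk[O_m]/(\theta_1,\dots,\theta_4))_1$, which has dimension $m-4$. Therefore
\[
\dim\big(R/(\theta_1,\dots,\theta_4)\big)_3=h_3(\Delta)+m-4 .
\]
The complexes $O_7*(O_3\sqcup O_3)$ and $O_6*(O_3\sqcup O_4)$ are homeomorphic and have the same face numbers, but their generic Hilbert functions differ.

\begin{thebibliography}{99}\small

\bibitem{BH} W.~Bruns and J.~Herzog, \emph{Cohen--Macaulay Rings}, revised edition, Cambridge University Press, 1998.

\bibitem{Fr} G.~Friedman, \emph{Singular Intersection Homology}, Cambridge University Press, 2020.

\bibitem{GM} M.~Goresky and R.~MacPherson, Intersection homology theory, \emph{Topology} 19 (1980), 135--162.

\bibitem{HN} P.~Hersh and I.~Novik, A short simplicial $h$-vector and the upper bound theorem, \emph{Discrete Comput. Geom.} 28 (2002), 283--289; arXiv:math/0111302.

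\bibitem{K94} G.~Kalai, Combinatorics and convexity, in \emph{Proceedings of the International Congress of Mathematicians (Z\"urich, 1994)}, Birkh\"auser, 1995, 1363--1374.

\bibitem{K02} G.~Kalai, Algebraic shifting, \emph{Adv. Stud. Pure Math.} 33 (2002), 121--163.

\bibitem{KN} S.~Klee and I.~Novik, Face enumeration on simplicial complexes, in \emph{Recent Trends in Combinatorics}, Springer, 2016; arXiv:1505.06380.

\bibitem{Klee} V.~Klee, On the number of vertices of a convex polytope, \emph{Canad. J. Math.} 16 (1964), 701--720.

\bibitem{McM} P.~McMullen, The maximum numbers of faces of a convex polytope, \emph{Mathematika} 17 (1970), 179--184.

\bibitem{MNS} E.~Miller, I.~Novik and E.~Swartz, Face rings of simplicial complexes with singularities, arXiv:1001.2812.

\bibitem{N98} I.~Novik, Upper bound theorems for homology manifolds, \emph{Israel J. Math.} 108 (1998), 45--82.

\bibitem{N05} I.~Novik, On face numbers of manifolds with symmetry, \emph{Adv. Math.} 192 (2005), 183--208.

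\bibitem{NS} I.~Novik and E.~Swartz, Face numbers of pseudomanifolds with isolated singularities, \emph{Math. Scand.} 110 (2012), 198--222.

\bibitem{Sie} P.~H.~Siegel, Witt spaces: a geometric cycle theory for $KO$-homology at odd primes, \emph{Amer. J. Math.} 105 (1983), 1067--1105.

\bibitem{St} R.~Stanley, The upper bound conjecture and Cohen--Macaulay rings, \emph{Stud. Appl. Math.} 54 (1975), 135--142.

\bibitem{Y} K.~Yanagawa, Alexander duality for Stanley--Reisner rings and squarefree $\mathbb N^n$-graded modules, \emph{J. Algebra} 225 (2000), 630--645.

\end{thebibliography}
\end{document}
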